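\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Stab}{\operatorname{Stab}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Static collisionless equilibria without axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct static, asymptotically flat solutions of the Einstein--Vlasov system, with compactly supported matter, whose only Killing field is the time translation. They form smooth families issuing from any isotropic spherical cluster with an analytic profile, however relativistic, and their group of spatial symmetries can be made equal to $\{\pm\mathrm{Id}\}$. We also obtain smooth, compactly supported steady states of the gravitational Vlasov--Poisson system whose density has neither an axis nor a plane of symmetry.
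\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the shapes that a self-gravitating collisionless gas can have in equilibrium. In general relativity, a static equilibrium consists of a metric $g=-e^{2\nu}dt^2+\gamma$ on $\R\times\R^3$ and a function $f\ge0$ on $T^*\R^3$, even in the momentum $p$, that solve the \emph{Einstein--Vlasov system}
\begin{equation}\label{eq:EV}
 \{E,f\}=0,\qquad \operatorname{Ein}(g)=8\pi T,\qquad
 T^{ab}=\int f\,p^ap^b\,\frac{dp}{p^0}.
\end{equation}
Here, $p^0=(1+|p|_\gamma^2)^{1/2}$, the components are taken in an orthonormal frame, and $E=e^\nu p^0$ is the particle energy. The first equation means that $f$ is constant along geodesics. The Newtonian counterpart is the \emph{Vlasov--Poisson system}
\begin{equation}\label{eq:VP}
 v\cdot\nabla_xf-\nabla\Phi\cdot\nabla_vf=0,\qquad
 \Delta\Phi=4\pi\rho,\qquad \rho=\int f\,dv,
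\end{equation}
with $\Phi\to0$ at infinity and $E=\Phi+|v|^2/2$.

In both theories, $f$ is a first integral of the motion in its own field. If $f$ depends on the energy alone, the matter behaves as a static fluid, and such a body is spherical. Any other equilibrium needs a further first integral, and the usual source of one is an axis of symmetry. This raises the question of whether the field of an isolated equilibrium must be axisymmetric. We show that it need not be.

\subsection{Isotropic clusters and stabilizers}

By an \emph{isotropic cluster} we mean a regular, asymptotically flat solution of \eqref{eq:EV} with compactly supported, nonzero matter, of the form
\[
 g_0=-e^{2\nu_0(r)}dt^2+\frac{dr^2}{1-2m(r)/r}+r^2d\Omega^2,
 \qquad f_0=F(E).
\]
We require $F$ to be continuous, to be positive and real analytic below a cutoff energy $E_0$, and to vanish above it. Newtonian isotropic clusters $(\Phi_0,F(E))$ are defined in the same way.

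The King profile and the polytropes $(1-E/E_0)_+^k$, $0<k<3/2$, give clusters of every central redshift \cite{RaRe}. At the edge of a cluster, $\nu_0$ crosses the value $\log E_0$ transversally, so the radius stays finite under small changes of the profile. Multiplying a polytrope by $\exp(-c/(1-E/E_0))$, with $c>0$ small, therefore gives clusters with $f_0\in C_c^\infty$. The same remarks apply in the Newtonian case.

For a static metric, we let $\Stab(g)$ be the group of isometries of $(\R^3,\gamma)$ that preserve $\nu$. For a solution of \eqref{eq:VP}, we let $\Stab(\rho)$ be the group of Euclidean isometries that preserve $\rho$. These groups measure the symmetry of the field. The symmetry of $f$ alone is easy to break, since in a Newtonian cluster one can reverse some orbits without changing the density \cite{LB60}.

\subsection{Historical comments}

Arguing from the classical integrals, Jeans concluded that every steady stellar system has an axis of symmetry \cite[\S\S337--338]{Je}. Symmetry theorems under assumptions on the form of $f$ are collected in \cite{AES}. Spherical solutions of \eqref{eq:VP} were studied in \cite{BFH}, and Rein \cite{Re} constructed axisymmetric ones. Astronomers have long used triaxial models, following Schwarzschild \cite{Sc}. These models rest at least in part on numerical computation, and those with separable potentials \cite{St,HZ} have infinite extent. The triaxial solutions of Freeman \cite{Fr} and Vandervoort \cite{Va} have rotating figures, so they do not solve \eqref{eq:VP}.

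For \eqref{eq:EV}, spherical solutions go back to Rein and Rendall \cite{ReRe}. The closest results to ours are those of Andr\'easson, Kunze and Rein, who constructed static \cite{AKR1} and rotating \cite{AKR2} axisymmetric solutions near the Newtonian limit; see also \cite{An}. Static perfect fluids are spherical \cite{MA}. Andersson, Beig and Schmidt \cite{ABS} obtained static spacetimes without spatial symmetry by using elastic matter, and they pointed out that all known collisionless equilibria are axisymmetric. We know of no later exception for \eqref{eq:EV}, and of no proof that \eqref{eq:VP} has a bounded, compactly supported solution with a non-axisymmetric density.

Our approach resembles that of the counterexamples to Grad's conjecture of G\'omez-Serrano, Liehr and Taylor \cite{GLT}. They turn a family of nested tori into coordinates and work in a thin torus. Their unknowns are analytic in a direction along the tori and only smooth across them, which controls an otherwise ill-posed problem, and they conclude with the Nash--Moser theorem. Our construction for kinetic matter shares these features. Their closed field lines have no counterpart here.

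We use three older ideas. The first is the recovery of a distribution function from its moments by analytic continuation, due to Lynden-Bell \cite{LB62} and to Hunter and Qian \cite{HQ}. The second is Gromov's method of inverting underdetermined operators by elimination \cite[\S2.3.8]{Gr}. The third is the use of compactly supported deformations as building blocks, as in \cite{Co,Ga}.

\subsection{The main results}

Given radii $0<r_1<\dots<r_N$ and unit vectors $n_1,\dots,n_N$, we set
\[
 C_j=\{x:|x|=r_j,\ x\cdot n_j=0\},\qquad
 \mathcal G=\{O\in O(3):On_j=\pm n_j\text{ for every }j\}.
\]

\begin{theorem}[Static spacetimes with finite symmetry]\label{thm:main}
For every isotropic cluster, there is $r_*>0$ with the following property. Let $r_N<r_*$, let $n_1,\dots,n_N$ be arbitrary, and let $\mathcal O$ be a neighborhood of $\bigcup_jC_j$. Then there is a family $(g_\eps,f_\eps)$, $|\eps|<\eps_0$, of static solutions of \eqref{eq:EV}, equal to the cluster at $\eps=0$, such that the following hold.
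\begin{enumerate}
\item (Localization). The differences $g_\eps-g_0$ and $f_\eps-F(E)$, with $E$ computed from $g_\eps$, are smooth in all variables including $\eps$. They are compactly supported in $\mathcal O$ and in $T^*\mathcal O$, respectively. In particular, $f_\eps$ has compact support and $g_\eps$ is Schwarzschild outside the matter.
\item (Exact stabilizer). If $\eps\ne0$, then $\Stab(g_\eps)=\mathcal G$.
\item (Killing fields). If $\eps\neq0$ and the $n_j$ are not all parallel, then every Killing field of $g_\eps$ is a constant multiple of $\pa_t$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Steady galaxies with finite symmetry]\label{thm:VP}
For every Newtonian isotropic cluster, assertions \textup{(1)} and \textup{(2)} hold for \eqref{eq:VP}, with $\Phi_\eps$ in place of $g_\eps$ and $\Stab(\rho_\eps)$ in place of $\Stab(g_\eps)$. The potential outside the matter is that of a point mass.
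\end{theorem}

Two orthogonal vectors give $\mathcal G\cong\mathbb Z_2^3$, the symmetry group of a triaxial ellipsoid. Three linearly independent vectors, no two of them orthogonal, give $\mathcal G=\{\pm\mathrm{Id}\}$. If $F$ is smooth, then all the solutions are smooth.

Each of our solutions is axisymmetric near each circle $C_j$, about an axis that depends on $j$. We do not decide whether there are smooth, compactly supported equilibria with no local symmetry, or with a non-axisymmetric exterior field.

\subsection{Strategy of the proof}

The population $F(E)$ is in equilibrium in every static field. We may therefore deform the cluster near each $C_j$ separately, provided that the deformation is exactly supported in a thin torus and that the additional particles never leave it.

\textbf{Choosing coordinates.} In a static axisymmetric metric, a distribution that depends on the energy and the axial angular momentum has isotropic pressure in the meridional planes. We use the lengths of the two Killing fields as coordinates. Isotropy then becomes one scalar equation for two unknown functions.

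\textbf{The linearized problem.} The usual elliptic formulation produces perturbations that extend to infinity. Instead, we use the surplus unknown to reduce the linearized equation to an ordinary differential equation across a family of nested tori. We integrate it inward from the outermost torus, which preserves the support. The reduction loses derivatives, so we apply the Nash--Moser theorem.

\textbf{The distribution function.} Recovering $f$ from the pressure is ill posed for smooth data. It has an explicit solution when the pressure is holomorphic along the tori, even if it is only smooth across them. The whole construction takes place in this class, which is large enough to contain functions supported in a solid torus. The correction to $f$ changes sign, but it is dominated by $F(E)$.

\subsection{Outline of the paper}

Section~\ref{sec:coord} derives the scalar equation and introduces the tori. Section~\ref{sec:lin} treats the linearization, and Section~\ref{sec:NM} constructs the metric near one circle. In Section~\ref{sec:f}, we find the distribution function. We assemble the spacetime and prove Theorem~\ref{thm:main} in Section~\ref{sec:sym}. Section~\ref{sec:newton} contains the shorter proof of Theorem~\ref{thm:VP}.

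\section{Coordinates and equations}\label{sec:coord}

\subsection{Flux coordinates}

Consider a metric
\begin{equation}\label{eq:warped}
 g=-e^{2\nu}dt^2+e^{2\psi}d\phi^2+h,
\end{equation}
where $h$ is a Riemannian metric on a surface and $\nu,\psi$ are functions on that surface. Where $d\nu\wedge d\psi\ne0$, we use $\tau=\nu+\psi$ and $\nu$ as coordinates. We define $a$, $\mu$, and $D$ by
\[
 e^a=|\nabla\tau|^2,\qquad \mu e^a=\langle\nabla\tau,\nabla\nu\rangle,
 \qquad D=|d\tau\wedge d\nu|^2,
\]
so that
\begin{equation}\label{eq:h}
 h=e^{-a}d\tau^2+e^aD^{-1}(d\nu-\mu\,d\tau)^2.
\end{equation}
A prime will always denote $\pa_\nu$ at fixed $\tau$. We set
\begin{equation}\label{eq:Hk}
 H=\pa_\tau+\mu\pa_\nu,\qquad \chi=De^{-2a},\qquad
 k=2\mu'-2+4\mu(1-\mu)+4\chi.
\end{equation}

\begin{lemma}\label{lem:iso}
The meridional block of $\operatorname{Ein}(g)$ is a multiple of $h$ if and only if
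\begin{equation}\label{eq:iso}
 \mu=\tfrac12-\tfrac14a'\qquad\text{and}\qquad HD=kD.
\end{equation}
In that case, it equals $8\pi Ph$, where
\begin{equation}\label{eq:P}
 8\pi P=e^a\bigl(\tfrac12Ha+1-\mu+\mu^2\bigr)-De^{-a}.
\end{equation}
\end{lemma}

\begin{proof}
By the curvature formulas for a warped product, the block is
\[
 -M+\bigl(\operatorname{tr}M+\langle\nabla\nu,\nabla\psi\rangle\bigr)h,
 \qquad M=\nabla^2\tau+d\nu^2+d\psi^2.
\]
Since $\nabla\tau=e^aH$, a local first integral $z$ of $H$ gives orthogonal coordinates in which $h=e^{-a}d\tau^2+B\,dz^2$. In these coordinates, $H$ is the $\tau$-derivative, $H\nu=\mu$, and $D=e^a\nu_z^2/B$. The $\tau\tau$, $\tau z$, and $zz$ components of $\nabla^2\tau$ are $\frac12Ha$, $\frac12a_z$, and $\frac12e^aHB$. Hence
\[
 M_{\tau z}=\nu_z\bigl(\tfrac12a'+2\mu-1\bigr),
\]
and the diagonal entries in an orthonormal frame are
\[
 M_{11}=e^a\bigl(\tfrac12Ha+\mu^2+(1-\mu)^2\bigr),\qquad
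 M_{22}=\tfrac12e^aH\log B+2De^{-a}.
\]
From $H\nu_z=\mu'\nu_z$, we obtain $H\log B=Ha+2\mu'-HD/D$. Thus, $M_{11}-M_{22}=\frac12e^a(HD/D-k)$, which proves the equivalence. When \eqref{eq:iso} holds, we have $8\pi P=M_{11}+\langle\nabla\nu,\nabla\psi\rangle$. Since $\langle\nabla\nu,\nabla\psi\rangle=e^a\mu(1-\mu)-De^{-a}$, this is \eqref{eq:P}.
\end{proof}

From now on, $\mu$ is defined by the first equation in \eqref{eq:iso}. It remains to solve
\begin{equation}\label{eq:E}
 \cE(D,a):=HD-kD=0.
\end{equation}

\subsection{The cluster near a circular orbit}

The pressure of the population $F(E)$ is
\[
 P_F(\nu)=\frac{4\pi}{3}e^{-4\nu}\int_{e^\nu}^{E_0}F(E)(E^2-e^{2\nu})^{3/2}\,dE,
\]
and its energy density is $-P_F-P_F'$. Both are real analytic for $e^\nu<E_0$. By the Tolman--Oppenheimer--Volkoff equations, $\nu_0$ and $m$ are therefore analytic inside the cluster for $r>0$, and
\[
 \omega:=r\,\pa_r\nu_0=\frac{m+4\pi r^3P_F}{r-2m}>0.
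\]
We put $\Lambda=r^2\omega/(1-\omega)$ and call a radius \emph{admissible} if
\begin{equation}\label{eq:adm}
 \omega<1,\qquad \frac{e^{2\nu_0}}{1-\omega}<E_0^2,\qquad
 \Lambda_r>0,\qquad r\omega_r\ne\frac{\omega}{1-2m/r}.
\end{equation}
The first three conditions say that there is a stable circular orbit, with squared angular momentum $\Lambda$ and with energy below $E_0$. Near the center, $\omega=cr^2+o(r^2)$ and $r\omega_r=2cr^2+o(r^2)$ with $c>0$. Thus, all radii below some $r_*>0$ are admissible.

Until Section~\ref{sec:sym}, we fix one admissible radius $r_1$ and one axis. A subscript $1$ on $\tau,\nu,\Lambda,X,Y$ denotes the value on the circle $C_1$. If $\vartheta$ is the latitude, then $\tau=\nu_0+\log(r\cos\vartheta)$, and the cluster has
\[
 e^{a_0}=\frac{(1-2m/r)(1+\omega)^2+\tan^2\vartheta}{r^2},\qquad
 D_0=\frac{(1-2m/r)\,\omega^2\tan^2\vartheta}{r^4}.
\]
The map $(r,\vartheta^2)\mapsto(\tau,\nu)$ is an analytic local diffeomorphism at $(r_1,0)$. Hence, $a_0$ and $D_0$ extend analytically to a full neighborhood of $(\tau_1,\nu_1)$. There, \eqref{eq:E} and \eqref{eq:P} hold with $P=P_F(\nu)$, by Lemma~\ref{lem:iso} and analytic continuation. Points of space correspond to $D_0\ge0$, and the equatorial plane corresponds to $D_0=0$.

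On the equatorial plane, $\mu=\omega/(1+\omega)$ and $d\tau/dr=(1+\omega)/r$, and $H$ is tangent to the curve $D_0=0$. We also have $(\vartheta^2)'=2(1+\omega)/\omega$ there. It follows that $D_0'>0$ and
\begin{equation}\label{eq:nondeg}
 H\mu-\tfrac12\chi'
 =\frac1{(1+\omega)^3}\Bigl(r\omega_r-\frac{\omega}{1-2m/r}\Bigr)\ne0
 \qquad\text{at }(\tau_1,\nu_1).
\end{equation}

\subsection{Nested tori and an adapted first integral}\label{ss:tori}

We set $X=e^{2\nu}$ and $Y=e^{2\nu-2\psi}=e^{4\nu-2\tau}$. For a metric of the form \eqref{eq:warped}, let $L$ be the axial angular momentum and $w\in\R^2$ the meridional momentum. Then
\begin{equation}\label{eq:energy}
 E^2=X+YL^2+X|w|^2.
\end{equation}
On the equatorial plane of the cluster, $Y_r=2Y(\omega-1)/r<0$. Thus, $X$ is a function of $Y$ there, with
\[
 \frac{dX}{dY}=-\Lambda,\qquad \frac{d^2X}{dY^2}=-\frac{\Lambda_r}{Y_r}>0.
\]
We let $2\kappa$ be the value of this second derivative at $Y_1$, and we define two fixed functions of $(\tau,\nu)$ by
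\begin{equation}\label{eq:xu}
 x=\sqrt\kappa\,(Y-Y_1),\qquad u=X-X_1+\Lambda_1(Y-Y_1)-\tfrac12x^2.
\end{equation}
At $(\tau_1,\nu_1)$, we have $u'=2X_1+4\Lambda_1Y_1>0$. Hence, both $(x,u)$ and $(\tau,u)$ are analytic coordinates near this point. On the curve $D_0=0$, we have $u=\frac12x^2+O(x^3)$, so that
\begin{equation}\label{eq:equator}
 u\ge c\,(\tau-\tau_1)^2\qquad\text{wherever }D_0\ge0,
\end{equation}
locally and for some $c>0$. The small positive levels of $u$ are therefore nested tori around $C_1$.

The functions
\[
 \ell=\frac{\Lambda_1-L^2}{\sqrt\kappa},\qquad
 I=E^2-X_1-Y_1L^2+\tfrac12\ell^2
\]
are first integrals for every metric of the form \eqref{eq:warped}. Substituting \eqref{eq:energy}, we find
\begin{equation}\label{eq:I}
 I=u+\tfrac12(\ell-x)^2+X|w|^2.
\end{equation}
In particular, a particle with $I\le\delta$ cannot cross the torus $u=\delta$.

\section{The nonlinear map and its linearization}\label{sec:lin}

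\subsection{Function spaces}

We fix $\varrho>0$ so small that the functions and coordinate changes of Section~\ref{sec:coord} are holomorphic near the bidisk $|\tau-\tau_1|\le\varrho$, $|u|\le\varrho$. We also require that $u'$ and $D_0'$ do not vanish there and that \eqref{eq:equator} holds at its real points. We will decrease $\varrho$ once more in the proof of Proposition~\ref{prop:inverse}. After that, we take $\delta>0$ sufficiently small compared with $\varrho^2$, and we put
\[
 K=\{\tau\in\mathbb C:|\tau-\tau_1|\le\varrho\}\times\{u\in\R:|u|\le\delta\}.
\]
We let $\cC$ be the space of $\varphi\in C^\infty(K)$ that are holomorphic in $\tau$, are real for real $\tau$, and vanish to infinite order at $u=\delta$. We grade $\cC$ by the $C^n$ norms and extend its elements by zero to $u>\delta$.

We use the terminology of Hamilton \cite{Ha}, and we first check that $\cC$ is tame. By the maximum principle, restriction to $|\tau-\tau_1|=\varrho$ identifies $\cC$ tamely with a space of smooth functions on $S^1\times[-\delta,\delta]$ that are flat at $u=\delta$. This space consists of the functions whose Fourier coefficients are real and vanish for negative indices, so it is the range of a tame projection. A partition of unity in $u$ realizes the functions flat at $u=\delta$ as a tame direct summand of $C^\infty\times C_0^\infty$, where $C^\infty_0$ denotes the functions flat at both ends. Both factors are tame by \cite[Part II, \S1.3]{Ha}.

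In the coordinates $(\tau,u)$, we have $\pa_\nu=u'\pa_u$, and the derivative in $\tau$ at fixed $\nu$ is a combination of $\pa_\tau$ and $\pa_u$ with holomorphic coefficients. Both operators preserve $\cC$. For $y=(D-D_0,\,a-a_0)\in\cC^2$, we write $\cE(y)=\cE(D,a)$. Since $\cE(0)=0$, this nonlinear differential operator is a smooth tame map from $\cC^2$ to $\cC$.

\subsection{An inverse up to a quadratic error}

Differentiating \eqref{eq:E}, and using $1-2\mu=a'/2$, we obtain
\[
 d\cE(y)(\dot D,\dot a)=\cL_1\dot D+\cL_2\dot a,
\]
where
\begin{equation}\label{eq:L12}
 \cL_1=H-k-4\chi,\qquad
 \cL_2=\tfrac12D\pa_\nu^2+\beta\pa_\nu+8D\chi,\qquad
 \beta=\tfrac12Da'-\tfrac14D'.
\end{equation}
Neither operator can be inverted in $\cC$ by direct integration. The vector field $H$ is tangent to the level $u=0$ at $\tau_1$, and $\cL_2$ is singular where $D=0$. We combine them to obtain a regular operator.

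\begin{proposition}\label{prop:inverse}
For $y$ in a neighborhood of zero in $\cC^2$, there are a linear map $V(y):\cC\to\cC^2$ and a bilinear map $Q(y):\cC\times\cC\to\cC$, both smooth tame jointly in all their arguments, such that
\begin{equation}\label{eq:quad}
 d\cE(y)V(y)q=q+Q(y)\{\cE(y),q\}.
\end{equation}
\end{proposition}

\begin{proof}
We put $\zeta=2\mu'+4\chi$. Our first step removes the derivative in $\tau$. We have
\begin{equation}\label{eq:comm}
 \cL_1\cL_2-\cL_2(H-\zeta)=[H,\cL_2]+(2\mu'-k)\cL_2+[\cL_2,\zeta].
\end{equation}
Since $[H,\pa_\nu]=-\mu'\pa_\nu$ and $[H,\pa_\nu^2]=-2\mu'\pa_\nu^2-\mu''\pa_\nu$, the right-hand side is an operator in $\pa_\nu$ alone. Its coefficient of $\pa_\nu^2$ is $\frac12(HD-kD)=\frac12\cE$. Its coefficient of $\pa_\nu$ is
\[
 H\beta+(\mu'-k)\beta+D\bigl(\zeta'-\tfrac12\mu''\bigr).
\]
To simplify it, we use the identities
\[
 HD=kD+\cE,\qquad H(D')=(HD)'-\mu'D',\qquad H(a')=-4H\mu,
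\]
together with $k'=2\mu''+2a'\mu'+4\chi'$. They give
\[
 H\beta+(\mu'-k)\beta
 =-D\bigl(2H\mu+\tfrac12\mu''+\chi'\bigr)+\tfrac12a'\cE-\tfrac14\cE'.
\]
Consequently,
\begin{equation}\label{eq:step1}
 \cL_1\cL_2-\cL_2(H-\zeta)=Db_1\pa_\nu+b_0+\mathcal R,
\end{equation}
where
\begin{align*}
 b_1&=\mu''+3\chi'-2H\mu,\\
 b_0&=(H+2\mu'-k)(8D\chi)+\tfrac12D\zeta''+\beta\zeta',\\
 \mathcal R&=\tfrac12\cE\,\pa_\nu^2+\bigl(\tfrac12a'\cE-\tfrac14\cE'\bigr)\pa_\nu.
\end{align*}

Our second step cancels the singular leading term. We define
\begin{equation}\label{eq:S}
 \cS\varphi=\bigl(-\cL_2\varphi',\ 2b_1\varphi+(H-\zeta)\varphi'\bigr).
\end{equation}
Applying \eqref{eq:step1} to $\varphi'$, we obtain
\[
 d\cE(y)\cS\varphi
 =\cL_2(2b_1\varphi)-Db_1\varphi''-b_0\varphi'-\mathcal R\varphi'
 =\cT\varphi-\mathcal R\varphi',
\]
where
\[
 \cT=e_1\pa_\nu+e_0,\qquad e_1=2Db_1'+2\beta b_1-b_0,\qquad e_0=\cL_2(2b_1).
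\]
At $y=0$ and at the point $(\tau_1,\nu_1)$, we have $D=0$, $\beta=-\frac14D'$, and $b_0=-\frac12D'(\mu''+2\chi')$. Hence
\[
 e_1=D'\bigl(H\mu-\tfrac12\chi'\bigr)\ne0
\]
at this point, by \eqref{eq:nondeg}. We decrease $\varrho$ so that $e_1\neq0$ on the bidisk when $y=0$. Then $e_1\ne0$ on $K$ for all small $y$, and $\cT:\cC\to\cC$ has the inverse
\[
 (\cT^{-1}q)(\tau,u)=\int_\delta^u
 \exp\Bigl(-\int_v^u\frac{e_0}{e_1u'}(\tau,\sigma)\,d\sigma\Bigr)
 \frac{q}{e_1u'}(\tau,v)\,dv.
\]
This formula preserves holomorphy, reality, and flatness at $u=\delta$. It is composed of nonlinear differential operators and integrations in $u$, so it is smooth tame in $(y,q)$. We set $V=\cS\cT^{-1}$. The error $-\mathcal R(\cT^{-1}q)'$ is bilinear in $\cE(y)$ and $q$, and it defines $Q$.
\end{proof}

\subsection{A nontrivial element of the kernel}

\begin{lemma}\label{lem:kernel}
There are $\xi\in\ker d\cE(0)$ and a real point $(\tau_*,u_*)\in K$ such that $D_0(\tau_*,u_*)>0$ and $\xi(\tau_*,u_*)\ne0$.
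\end{lemma}

\begin{proof}
All operators in this proof are evaluated at $y=0$. We take $\alpha\in\cC$ that is not identically zero on $u>0$, and we put $\varphi=\cT^{-1}\cL_2\alpha$. Then $\xi=(0,\alpha)-\cS\varphi$ lies in the kernel.

Suppose that $\xi$ vanishes on $u>0$. By \eqref{eq:S}, we have $\cL_2\varphi'=0$ there. If $\tau$ is real and $|\tau-\tau_1|\ge\varrho/2$, then \eqref{eq:equator} shows that $D_0(\tau,u)\neq0$ for all $|u|\le\delta$. For such $\tau$, the equation $\cL_2\varphi'=0$ is a regular linear ordinary differential equation with zero data at $u=\delta$, so $\varphi=0$. By holomorphy, $\varphi$ vanishes on all of $u>0$. Then so does $\alpha$, which is a contradiction.

Thus, $\xi(\cdot,u_*)\not\equiv0$ for some $u_*>0$. Since $D_0(\tau_1,u_*)>0$ and $\xi$ is holomorphic in $\tau$, we can take $\tau_*$ close to $\tau_1$.
\end{proof}

We let $\lambda:\cC^2\to\R$ be a multiple of the value of one component at $(\tau_*,u_*)$, chosen so that $\lambda(\xi)=1$.

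\section{Solutions in a thin torus}\label{sec:NM}

\subsection{Applying the Nash--Moser theorem}

We use the implicit function theorem with quadratic error \cite[Part III, Theorem 3.3.1]{Ha}, in the following form. Let $\mathcal A(\eps,y)$ be a smooth tame map between tame spaces, defined near $(0,0)$, with $\mathcal A(0,0)=0$. Suppose that there are smooth tame maps $\widetilde V$, linear in $q$, and $\widetilde Q$, bilinear in its last two arguments, such that
\[
 d_y\mathcal A(\eps,y)\,\widetilde V(\eps,y)q=q+\widetilde Q(\eps,y)\{\mathcal A(\eps,y),q\}.
\]
Then there is a smooth map $\eps\mapsto y_\eps$, defined near zero, with $y_0=0$ and $\mathcal A(\eps,y_\eps)=0$.

\begin{proposition}\label{prop:branch}
There is a smooth curve $\eps\mapsto y_\eps\in\cC^2$, defined near zero, such that $y_0=0$, $\cE(y_\eps)=0$, and $\lambda(y_\eps)=\eps$.
\end{proposition}

\begin{proof}
We take $\mathcal A(\eps,y)=(\cE(y),\lambda(y)-\eps)\in\cC\times\R$ and set
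\[
 \xi(y)=\xi-V(y)\,d\cE(y)\xi.
\]
Since $\xi(0)=\xi$, we have $\lambda(\xi(y))\ne0$ for small $y$. By \eqref{eq:quad}, we also have $d\cE(y)\xi(y)=-Q(y)\{\cE(y),d\cE(y)\xi\}$. We define
\[
 \widetilde V(y)(q,c)=V(y)q+\frac{c-\lambda(V(y)q)}{\lambda(\xi(y))}\,\xi(y).
\]
Then $\lambda(\widetilde V(y)(q,c))=c$, and $d\cE(y)\widetilde V(y)(q,c)-q$ is a smooth tame expression that is bilinear in $\cE(y)$ and $(q,c)$. Hence, the theorem applies.
\end{proof}

\subsection{Reconstruction of the metric}\label{ss:metric}

We write $(D,a)=(D_0,a_0)+y_\eps$. In the cluster, let $U$ be the open solid torus around $C_1$ defined by $u<2\delta$. Its cross-section has diameter $O(\sqrt\delta)$. The functions $\tau$ and $s=\operatorname{sgn}(\vartheta)\sqrt{D_0}$ are smooth coordinates on this cross-section, and we keep them fixed as $\eps$ varies.

We define the new function $\nu$ on $U$ by the equation
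\[
 D(\tau,\nu)=s^2.
\]
For small $\eps$, we have $D'>0$, so $\nu$ is a smooth function of $(\tau,s^2,\eps)$. It equals $\nu_0$ when $\eps=0$, and also at all points of $U$ where the original value of $u$ is at least $\delta$. From now on, $u$, $x$, and the other functions of $(\tau,\nu)$ are evaluated with the new $\nu$. Thus, $u>-\delta$ and $|x|\le C\sqrt\delta$ on $U$, and $\{u\le\delta\}$ is a compact subset of $U$ that does not depend on $\eps$.

Equation \eqref{eq:E} gives $2s\,ds=D'(d\nu-\mu\,d\tau)+ks^2d\tau$. Hence, \eqref{eq:warped} and \eqref{eq:h} become
\begin{equation}\label{eq:geps}
 g_\eps=-e^{2\nu}dt^2+e^{2\tau-2\nu}d\phi^2+e^{-a}d\tau^2
 +\frac{e^a}{(D')^2}\,(2\,ds-ks\,d\tau)^2.
\end{equation}
This metric is smooth and nondegenerate across $s=0$. It is invariant under rotations about the axis, under $\phi\mapsto-\phi$, and under $s\mapsto-s$. It agrees with $g_0$ where $u\ge\delta$ and when $\eps=0$.

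By Lemma~\ref{lem:iso} and continuity at $s=0$, the meridional block of $\operatorname{Ein}(g_\eps)$ is $8\pi Ph$. Formula \eqref{eq:P} shows that
\begin{equation}\label{eq:Pclass}
 P-P_F(\nu)\in\cC,
\end{equation}
and that this difference depends smoothly on $\eps$ and vanishes at $\eps=0$.

\section{Recovering the distribution function}\label{sec:f}

\subsection{An inversion formula}

For a function $\Gamma(\ell,I)$ that vanishes for $I\ge\delta$, we set
\[
 (\cI\Gamma)(x,u)=\int_{\R^3}\Gamma\bigl(x+\eta_1,\,u+\tfrac12|\eta|^2\bigr)\,d\eta.
\]

\begin{lemma}\label{lem:abel}
Let $b>4\sqrt\delta$, and let $S(x,u)$ be smooth on $\{x\in\mathbb C:|x|\le b\}\times[-\delta,\infty)$. Suppose that $S$ is holomorphic in $x$, is real for real $x$, and vanishes for $u\ge\delta$. For real $|\ell|\le b-2\sqrt\delta$ and $I\ge-\delta$, define
\begin{equation}\label{eq:Gamma}
 \Gamma(\ell,I)=-\frac1{(2\pi)^3}\int_{\R^3}
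 (\pa_u^3S)\bigl(\ell+i\eta_1,\,I+\tfrac12|\eta|^2\bigr)\,d\eta.
\end{equation}
Then $\Gamma$ is smooth and real, it vanishes for $I\ge\delta$, and $\cI\Gamma=S$ for real $|x|\le b-4\sqrt\delta$ and $u\ge-\delta$.
\end{lemma}

\begin{proof}
Only $|\eta|\le2\sqrt\delta$ contributes to either integral, so all the expressions are defined and smooth. Reality follows from the substitution $\eta_1\mapsto-\eta_1$. We have
\[
 \cI\Gamma(x,u)=-\frac1{(2\pi)^3}\int_{\R^6}(\pa_u^3S)
 \bigl(x+\eta_1+i\tilde\eta_1,\,u+\tfrac12|\eta|^2+\tfrac12|\tilde\eta|^2\bigr)\,d\eta\,d\tilde\eta.
\]
The second argument is constant on circles about the origin in the $(\eta_1,\tilde\eta_1)$-plane. By the mean value property of holomorphic functions, we may replace the first argument by $x$. Polar coordinates in $\R^6$ then give
\[
 \cI\Gamma(x,u)=-\int_0^\infty\tfrac12\sigma^2\,\pa_u^3S(x,u+\sigma)\,d\sigma=S(x,u).\qedhere
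\]
\end{proof}

\subsection{The Einstein--Vlasov equations in the torus}

\begin{proposition}\label{prop:ring}
For small $\eps$, there is $G_\eps\in C_c^\infty(T^*U)$ such that $F(E)+G_\eps$ is nonnegative and solves \eqref{eq:EV} on $U$ with the metric \eqref{eq:geps}. The function $G_\eps$ depends only on $E$ and $L^2$, is smooth in $\eps$, and vanishes at $\eps=0$.
\end{proposition}

\begin{proof}
We express
\[
 S=\frac{4X^2}{\sqrt{\kappa Y}}\,\bigl(P-P_F(\nu)\bigr)
\]
in the coordinates $(x,u)$. The change from $(\tau,u)$ to $(x,u)$ is holomorphic and leaves $u$ unchanged. By \eqref{eq:Pclass}, $S$ therefore satisfies the hypotheses of Lemma~\ref{lem:abel} for some $b>0$ independent of $\delta$. With $\Gamma$ as in \eqref{eq:Gamma}, we set
\[
 G_\eps=-E\,|L|\,\pa_I\Gamma(\ell,I)\quad\text{where }I\le\delta,
 \qquad G_\eps=0\quad\text{elsewhere in }T^*U.
\]
By \eqref{eq:I}, the set $I\le\delta$ is compact in $T^*U$, and on it we have $I>-\delta$ and $|\ell|\le C\sqrt\delta$. For small $\delta$, these points lie in the domain of $\Gamma$, and $L^2$ is close to $\Lambda_1>0$. Thus, $G_\eps$ is smooth and compactly supported. It solves the Vlasov equation because $E$ and $L$ are conserved in $U$.

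On the support of $G_\eps$, we have
\[
 E^2=X_1+Y_1\Lambda_1+O(\sqrt\delta)=\frac{e^{2\nu_1}}{1-\omega(r_1)}+O(\sqrt\delta).
\]
By \eqref{eq:adm}, $F(E)$ has a positive lower bound there that is independent of $\eps$. Since $G_\eps\to0$ uniformly, $F(E)+G_\eps\ge0$ for small $\eps$.

We now check the Einstein equations. The distribution is even in $L$ and invariant under rotations of $w$. Its stress tensor is therefore diagonal, with isotropic meridional pressure. We have $dp/p^0=\sqrt Y\,E^{-1}\,dL\,dw$. We substitute $\eta_1=\ell-x$ and $(\eta_2,\eta_3)=\sqrt{2X}\,w$, taking both signs of $L$ into account. By \eqref{eq:I}, the meridional pressure of $G_\eps$ is
\[
 \int G_\eps w_1^2\,\frac{dp}{p^0}
 =-\frac{\sqrt{\kappa Y}}{4X^2}\int_{\R^3}\eta_2^2\,
 (\pa_I\Gamma)\bigl(x+\eta_1,u+\tfrac12|\eta|^2\bigr)\,d\eta
 =\frac{\sqrt{\kappa Y}}{4X^2}\,\cI\Gamma.
\]
In the last step, we integrated by parts in $\eta_2$. By Lemma~\ref{lem:abel}, this pressure equals $P-P_F(\nu)$. Hence, the meridional block of $\Theta=\operatorname{Ein}(g_\eps)-8\pi T$ vanishes.

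In the orthonormal frame, $\Theta$ now has only the two diagonal entries $\Theta_{tt}$ and $\Theta_{\phi\phi}$. It is divergence free, by the Bianchi identity and the Vlasov equation. The meridional part of this condition reads
\[
 \Theta_{tt}\,d\nu-\Theta_{\phi\phi}\,d\psi=0.
\]
Since $d\nu\wedge d\psi\ne0$ for $s\ne0$, we conclude that $\Theta=0$.
\end{proof}

\section{Assembling the spacetime and computing its symmetries}\label{sec:sym}

\subsection{Inserting the tori}\label{ss:insert}

We choose $d>0$ so that the shells $\Sigma_j=\{|r-r_j|\le2d\}$ are disjoint and avoid the origin. We apply Sections~\ref{sec:coord}--\ref{sec:f} to each pair $(r_j,n_j)$. We take the tori $U_j$ so thin that $\overline{U_j}\subset\mathcal O\cap\{|r-r_j|<d\}$, that $\overline{U_j}$ avoids the axis $\R n_j$, and that the rays from the origin that meet $\bigcup_j\overline{U_j}$ fill less than half of the sphere of directions.

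We define $g_\eps$ by \eqref{eq:geps} in each $U_j$ and set $g_\eps=g_0$ elsewhere. We extend the functions $G_{\eps,j}$ by zero and put
\[
 f_\eps=F(E)+\sum_jG_{\eps,j}.
\]
Outside the tori, $(g_\eps,f_\eps)$ is the original cluster. Proposition~\ref{prop:ring} therefore shows that it solves \eqref{eq:EV} everywhere. For small $\eps$, the origin is the only critical point of $\nu$, and each $\Sigma_j$ is the preimage of an interval under $\nu$.

\subsection{Killing fields in a shell}

We write $K_j$ for the generator of the rotations about $n_j$. It is a Killing field of $\gamma$ on $\Sigma_j$, and it preserves $\nu$.

\begin{lemma}\label{lem:shell}
If $\eps\ne0$, then every Killing field of $(\Sigma_j,\gamma)$ that preserves $\nu$ is a multiple of $K_j$.
\end{lemma}

\begin{proof}
Such a field is determined by its restriction to the collar $r_j+d<r<r_j+2d$, where it is a rotation. These fields thus form a subalgebra of $\mathfrak{so}(3)$ that contains $K_j$. If the lemma fails, this subalgebra is all of $\mathfrak{so}(3)$.

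In that case, it acts faithfully on each level set of $\nu$, because a Killing field that vanishes on a hypersurface is zero. Each level set is then a round sphere on which the action is transitive. In particular, $|\nabla\nu|^2$ is a function $J(\nu)$. The flow of $\nabla\nu/|\nabla\nu|^2$ commutes with the action, so it gives coordinates in which
\[
 \gamma=\frac{d\nu^2}{J(\nu)}+R(\nu)^2d\Omega^2,\qquad K_j=\pa_\phi.
\]
Near the axis $\R n_j$, the metric and the lapse are those of the cluster. Hence, $J$ and $R$ are the same functions as for the cluster. Since $\tau=\nu+\log|K_j|$, the functions $D$ and $a$ of $(\tau,\nu)$ must agree with $D_0$ and $a_0$ at every point where $D>0$. For small $\eps$, the point $(\tau_*,u_*)$ is one of these. This gives $\eps=\lambda(y_\eps)=0$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
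Section~\ref{ss:insert} gives the family and assertion (1).

We turn to (2). Every $O\in\mathcal G$ preserves each $U_j$ and acts on it by a combination of the symmetries listed after \eqref{eq:geps}. Thus, $\mathcal G\subset\Stab(g_\eps)$.

Conversely, let $\Psi\in\Stab(g_\eps)$. It fixes the origin, which is the only critical point of $\nu$, and we put $O=d\Psi(0)\in O(3)$. By our choice of the tori, there is a nonempty open set of directions $\theta$ such that the rays through $\theta$ and $O\theta$ avoid every $\overline{U_j}$. These rays are geodesics of $\gamma$, so $\Psi(r\theta)=rO\theta$.

Since $\Psi$ preserves $\nu$, it preserves each shell $\Sigma_j$ and its outer collar. On the collar, it is an isometry of the cluster that preserves $r$, so it is given by an element of $O(3)$. This element agrees with $O$ on an open set of directions and hence equals $O$. It follows that $\Psi_*K_j$ is a Killing field of $\Sigma_j$ that preserves $\nu$ and is a rotation about $On_j$ on the collar. By Lemma~\ref{lem:shell}, $On_j=\pm n_j$. Therefore, $O\in\mathcal G$. The isometries $\Psi$ and $O$ have the same value and derivative at the origin, so $\Psi=O$.

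For (3), let $Z$ be a Killing field of $g_\eps$. In the Schwarzschild exterior, it is the sum of $c\,\pa_t$ and a rotation. Thus, the Killing field $[\pa_t,Z]$ vanishes on an open set, and hence everywhere. Consequently, $Z$ projects to a complete Killing field of $\gamma$ that preserves $\nu$. Its flow lies in $\mathcal G$, which is finite because the $n_j$ are not all parallel. The rotation is therefore zero. We conclude that $Z=c\,\pa_t$ in the exterior, and hence everywhere.
\end{proof}

\section{The Newtonian case}\label{sec:newton}

Here, there is no analogue of \eqref{eq:E} to solve, and we can prescribe the potential directly.

\begin{proof}[Proof of Theorem~\ref{thm:VP}]
The density $\rho_F(\Phi)=\int F(\Phi+|v|^2/2)\,dv$ is analytic for $\Phi<E_0$. Hence, $\Phi_0$ is analytic inside the cluster for $r>0$. We choose $r_*$ so that the energy $\Phi_0+\frac12r\,\pa_r\Phi_0$ of the circular orbits is below $E_0$ for $r<r_*$.

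We work near one circle, in cylindrical coordinates $(R,\phi,z)$ about its axis, and set $X=\Phi$ and $Y=1/(2R^2)$. On the equatorial plane, $dX/dY=-\Lambda$, where $\Lambda=r^3\pa_r\Phi_0$ is the product of $r$ and the enclosed mass. Since $\Lambda_r>0$, we have $d^2X/dY^2>0$. We may thus define $\kappa$, $x$, $u$, and $\ell$ as in Section~\ref{ss:tori}. The first integral is now
\[
 I=E-X_1-Y_1L^2+\tfrac12\ell^2=u+\tfrac12(\ell-x)^2+\tfrac12|w|^2.
\]

In the cluster, $z^2=Z_0(x,u)$ for a function $Z_0$ that is analytic near $(0,0)$, with $\pa_uZ_0>0$. We fix a small $\delta$ and a nonzero $B\in C_c^\infty((0,\delta))$. On the torus $U=\{u<2\delta\}$ of the cluster, we define a new function $u$ by
\[
 z^2=Z(x,u):=Z_0(x,u)+\eps B(u),
\]
and we recover $\Phi_\eps=X$ from \eqref{eq:xu}. For small $\eps\ne0$, the difference $W=\Phi_\eps-\Phi_0$ is smooth, nonzero, axisymmetric, even in $z$, and compactly supported in $U$.

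Implicit differentiation gives
\[
 u_x=-\frac{Z_x}{Z_u},\qquad u_{zz}=\frac2{Z_u}-\frac{4ZZ_{uu}}{Z_u^3},
\]
and similarly for $u_{xx}$. Thus, $\Delta\Phi_\eps$ is a polynomial in $Z$, its derivatives, and $1/Z_u$, with coefficients analytic in $x$. It follows that
\[
 S(x,u)=\frac R{\sqrt\kappa}\Bigl(\frac{\Delta\Phi_\eps}{4\pi}-\rho_F(\Phi_\eps)\Bigr)
\]
is holomorphic in $x$, on a disk independent of $\delta$, and smooth in $(u,\eps)$. It vanishes for $u\notin\operatorname{supp}B$ and for $\eps=0$. We apply Lemma~\ref{lem:abel} and set $G_\eps=|L|\,\Gamma(\ell,I)$ where $I\le\delta$, and $G_\eps=0$ elsewhere. Since $dv=R^{-1}dL\,dw$, we obtain
\[
 \int G_\eps\,dv=\frac{\sqrt\kappa}{R}\,\cI\Gamma
 =\frac{\Delta\Phi_\eps}{4\pi}-\rho_F(\Phi_\eps).
\]
As in Proposition~\ref{prop:ring}, $G_\eps$ is a smooth, compactly supported first integral, and $F(E)+G_\eps\ge0$ for small $\eps$. Carrying this out near each circle gives a solution of \eqref{eq:VP} with $\Phi_\eps=\Phi_0+\sum_jW_j$. This proves (1).

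Every element of $\mathcal G$ preserves $\Phi_\eps$ and hence $\rho_\eps$. Conversely, an isometry $O$ that preserves $\rho_\eps$ preserves $\Phi_\eps$. For small $\eps$, the origin is the only critical point of $\Phi_\eps$, so $O\in O(3)$. The functions $W_j$ are supported in disjoint shells, so $O$ preserves each of them. If $On_j\ne\pm n_j$, then $W_j$ is invariant under the rotations about two different axes and is therefore radial. Since it vanishes on the axis $\R n_j$, it is zero, which is impossible for $\eps\neq0$. Hence, $\Stab(\rho_\eps)=\mathcal G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AES} J. An, N. W. Evans and J. L. Sanders, Reflection symmetries of isolated self-consistent stellar systems, arXiv:1610.01701.

\bibitem{ABS} L. Andersson, R. Beig and B. G. Schmidt, Static self-gravitating elastic bodies in Einstein gravity, \emph{Comm. Pure Appl. Math.} 61 (2008), arXiv:gr-qc/0611108.

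\bibitem{An} H. Andr\'easson, The Einstein--Vlasov system/kinetic theory, \emph{Living Rev. Relativ.} 14 (2011), arXiv:1106.1367.

\bibitem{AKR1} H. Andr\'easson, M. Kunze and G. Rein, Existence of axially symmetric static solutions of the Einstein--Vlasov system, \emph{Comm. Math. Phys.} 308 (2011), arXiv:1006.1225.

\bibitem{AKR2} H. Andr\'easson, M. Kunze and G. Rein, Rotating, stationary, axially symmetric spacetimes with collisionless matter, \emph{Comm. Math. Phys.} 329 (2014), arXiv:1212.5028.

\bibitem{BFH} J. Batt, W. Faltenbacher and E. Horst, Stationary spherically symmetric models in stellar dynamics, \emph{Arch. Rational Mech. Anal.} 93 (1986).

\bibitem{Co} J. Corvino, Scalar curvature deformation and a gluing construction for the Einstein constraint equations, \emph{Comm. Math. Phys.} 214 (2000).

\bibitem{Fr} K. C. Freeman, Structure and evolution of barred spiral galaxies, II, \emph{Mon. Not. R. Astron. Soc.} 134 (1966).

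\bibitem{Ga} A. V. Gavrilov, A steady Euler flow with compact support, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{GLT} J. G\'omez-Serrano, L. Liehr and M. A. Taylor, Counterexamples to Grad's conjecture, arXiv:2609.24739.

\bibitem{Gr} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.

\bibitem{HQ} C. Hunter and E. Qian, Two-integral distribution functions for axisymmetric galaxies, \emph{Mon. Not. R. Astron. Soc.} 262 (1993).

\bibitem{HZ} C. Hunter and P. T. de Zeeuw, Triaxial galaxy models with thin tube orbits, \emph{Astrophys. J.} 389 (1992).

\bibitem{Je} J. H. Jeans, \emph{Astronomy and Cosmogony}, Cambridge University Press, 1928.

\bibitem{LB60} D. Lynden-Bell, Can spherical clusters rotate?, \emph{Mon. Not. R. Astron. Soc.} 120 (1960).

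\bibitem{LB62} D. Lynden-Bell, Stellar dynamics: exact solution of the self-gravitation equation, \emph{Mon. Not. R. Astron. Soc.} 123 (1962).

\bibitem{MA} A. K. M. Masood-ul-Alam, Proof that static stellar models are spherical, \emph{Gen. Relativity Gravitation} 39 (2007).

\bibitem{RaRe} T. Ramming and G. Rein, Spherically symmetric equilibria for self-gravitating kinetic or fluid models in the nonrelativistic and relativistic case: a simple proof for finite extension, \emph{SIAM J. Math. Anal.} 45 (2013).

\bibitem{Re} G. Rein, Stationary and static stellar dynamic models with axial symmetry, \emph{Nonlinear Anal.} 41 (2000), arXiv:math-ph/9806005.

\bibitem{ReRe} G. Rein and A. D. Rendall, Smooth static solutions of the spherically symmetric Vlasov--Einstein system, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 59 (1993).

\bibitem{Sc} M. Schwarzschild, A numerical model for a triaxial stellar system in dynamical equilibrium, \emph{Astrophys. J.} 232 (1979).

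\bibitem{St} T. S. Statler, Self-consistent models of perfect triaxial galaxies, \emph{Astrophys. J.} 321 (1987).

\bibitem{Va} P. O. Vandervoort, The equilibrium of a galactic bar, \emph{Astrophys. J.} 240 (1980).

\end{thebibliography}

\end{document}
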